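\documentclass[10pt]{amsart}
\usepackage{amssymb,amsfonts,amsthm}
\usepackage[leqno]{amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{thm}{section}
\numberwithin{equation}{section}

\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sy}{\mathcal{S}_n}
\newcommand{\ep}{\varepsilon}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}
\title[No Gidas--Spruck exponent for fully nonlinear equations]{There is no Gidas--Spruck exponent for general fully nonlinear elliptic equations}
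\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a uniformly elliptic, positively homogeneous operator $F$, let $E(F)$ be the set of $p>1$ for which
\[
F(D^2u)=u^p
\]
has a positive solution in $\R^n$. For the Laplacian, the theorem of Gidas and Spruck gives $E(F)=[2^*,\infty)$, where $2^*=(n+2)/(n-2)$. Armstrong and Sirakov asked whether that theorem extends to fully nonlinear equations. We show that in their class of operators it does not, in any dimension $n\ge4$. The set $E(F)$ is always closed, and just below $2^*$ it obeys no other restriction: there is $\nu>0$ such that every closed $K\subseteq[2^*-\nu,2^*]$ satisfies $K\cup[2^*,\infty)=E(F)$ for some smooth $F$. The operator coincides with the Laplacian on all radial functions.
\end{abstract}

\maketitle

\section{Introduction and main results}

Liouville theorems for superlinear elliptic equations are the basis of the blow-up method for a priori estimates. Their prototype concerns the \emph{Emden--Fowler equation}
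\begin{equation}\label{lapl}
-\Delta u=u^p,\qquad p>1,
\end{equation}
whose solvability in $\R^n$ is decided by comparing $p$ with a single number. Our subject is the fully nonlinear equation
\begin{equation}\label{model}
F(D^2u)=u^p\quad\mbox{in }\R^n,
\end{equation}
understood in the viscosity sense. As in \cite{AS}, $F$ is an \emph{Isaacs operator}. This means that, for some $0<\lambda\le\Lambda$ and all symmetric matrices $M,N$,
\begin{itemize}
\item[(H1)] $\lambda\trace N\le F(M-N)-F(M)\le\Lambda\trace N$ if $N\ge0$;
\item[(H2)] $F(tM)=tF(M)$ if $t\ge0$.
\end{itemize}
We study the set
\[
E(F):=\{p>1:\ \eqref{model}\mbox{ has a positive solution}\}.
\]
For the Laplacian it is known completely. Write $2^*:=(n+2)/(n-2)$.

\begin{thm}[\cite{GS,CGS}]\label{thmGS}
Let $n\ge3$. Equation \eqref{lapl} has no positive solution in $\R^n$ if $p<2^*$. If $p=2^*$, its positive solutions are obtained by translation and scaling from
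\[
U(x):=\Big(1+\frac{|x|^2}{n(n-2)}\Big)^{-(n-2)/2}.
\]
\end{thm}

It is classical that positive radial solutions exist for all $p\ge2^*$. Thus $E(-\Delta)=[2^*,\infty)$.

For \emph{supersolutions} there is a critical exponent whatever the operator. Cutr\`i and Leoni \cite{CL} found it for Pucci's operators. Armstrong and Sirakov found it in general, in terms of the number $\alpha^*(F)$ for which the fundamental solution of $F$ is $(-\alpha^*(F))$-homogeneous; see \cite{ASS}.

\begin{thm}[\cite{AS}]\label{thmAS}
Let $F$ satisfy (H1)--(H2) and let $p>1$. Then \eqref{model} has a positive supersolution if and only if $\alpha^*(F)>2/(p-1)$.
\end{thm}

The same authors left open whether the theorem of Gidas and Spruck, which is about \emph{solutions}, also has a fully nonlinear counterpart. The radial theory suggests that it should. Felmer and Quaas \cite{FQ} proved that for each Pucci operator one exponent separates nonexistence from existence of radial solutions, and that it is the only exponent with a fast decaying radial solution. See also \cite{MNP}, where the nonradial problem is recorded as open, and \cite{EFQ}. One would therefore expect $E(F)=[p^*(F),\infty)$ for some number $p^*(F)$.

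Our main result shows that this is false, and that \emph{any closed set} can appear in $E(F)$.

\begin{thm}\label{main}
Let $n\ge4$ and $0<\ep_0<1$. There is $\nu>0$ with the following property. For every closed set $K\subseteq[2^*-\nu,2^*]$ there is an operator $F$, smooth away from the zero matrix and satisfying (H1)--(H2) with $\lambda=1/4$, $\Lambda=3$, such that
\[
E(F)=K\cup[2^*,\infty).
\]
In addition:
\begin{enumerate}
\item $|F(M)+\trace M|\le\ep_0|\trace M|$ for all $M$;
\item $F(M)=-\trace M$ if $M$ has an eigenvalue of multiplicity at least $n-1$;
\item for each $p\in K$, equation \eqref{model} has a smooth solution which lies between two positive multiples of $(1+|x|)^{2-n}$.
\end{enumerate}
\end{thm}

The Liouville theorem contained in this statement applies to all positive viscosity solutions, with no assumption of symmetry, boundedness or decay.

Taking for $K$ one point below $2^*$, we see that the Liouville property can fail at one exponent and hold at all nearby exponents. Taking a Cantor set, we get uncountably many thresholds. Taking an interval, we get fast decaying solutions for a continuum of exponents. None of this can be detected by the usual invariants. By (i), the equation $F(D^2u)=0$ has the same solutions, subsolutions and supersolutions as Laplace's equation, so $\alpha^*(F)=n-2$. By (ii), equations \eqref{lapl} and \eqref{model} have the same radial solutions.

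The next proposition shows that the closedness of $K$ is necessary. It also shows that, for the operators in Theorem \ref{main}, the basic interior estimate holds exactly when $p\in(1,2^*)\setminus K$. Its proof is the argument of Pol\'a\v cik, Quittner and Souplet \cite{PQS}.

\begin{prop}\label{closed}
Let $F$ satisfy (H1)--(H2).
\begin{enumerate}
\item We have $p\notin E(F)$ if and only if there is $C$ such that every positive solution of $F(D^2u)=u^p$ in every domain $\Omega\ne\R^n$ satisfies $u\le C\dist(\cdot,\partial\Omega)^{-2/(p-1)}$.
\item If $p\in E(F)$, then \eqref{model} has a \emph{normalized} solution, that is, a positive solution with $u(0)=1=\max u$.
\item The set $E(F)$ is closed in $(1,\infty)$.
\end{enumerate}
\end{prop}

Solutions below the Sobolev exponent are known to occur in other settings; a recent example is the lattice equation studied by Garay and Novoa \cite{GN}. We know of no earlier example of an Isaacs operator for which $E(F)$ is disconnected.

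Three ideas in the proof have precedents. Defining an operator by prescribing it on the Hessians of chosen functions is the method of Nadirashvili and Vl\u{a}du\c{t} \cite{NV}. Our use of the Hopf map is suggested by the Lawson--Osserman cone \cite{LO}, which yields nonlinear homogeneous solutions of order one of nondivergence equations in $\R^4$; see \cite{HNY}. Playing the Pohozaev identity against the sign of the regular part of a concentrating solution goes back to Schoen; see \cite{Li}. The new points are a degeneracy of the linearized equation which reacts to changes of $p$, and a way of saturating it that keeps \emph{all} entire solutions under control.

\begin{remark}
The number $\nu$ comes from a compactness argument and is not explicit. Our operators are neither convex, nor concave, nor rotationally invariant, and the theorem says nothing about those classes. The method does not cover $n=2,3$. In view of the rigidity theorem of \cite{HNY}, low dimensions may behave differently.
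\end{remark}

Section \ref{prelim} collects the known facts we need. All the results above are proved in Section \ref{proofs}.

\section{Notation and some known results}\label{prelim}

The space of symmetric matrices is $\Sy$, with $M:N=\trace(MN)$, and we put $\tau(M):=-\trace M$. We write $r=|x|$, $\Gamma$ for the Newtonian kernel, and $\dot H^1$ for the completion of $C_c^\infty(\R^n)$ in the norm $\|D\phi\|_{L^2}$. Integrals are over $\R^n$, and we pass to subsequences without comment. From now on $n\ge4$ and
\begin{gather*}
q:=2^*,\qquad \rho:=\frac{r^2}{n(n-2)},\qquad V:=qU^{q-1},\qquad L:=\Delta+V,\\
Q(\phi):=\int|D\phi|^2-V\phi^2,\qquad Z:=x\cdot DU+\frac{n-2}2U=\frac{n-2}2\,\frac{1-\rho}{(1+\rho)^{n/2}}.
\end{gather*}
Scale invariance gives $LZ=0$ and $\int ZU^q=0$. Since $Z$ changes sign once and $U$ is decreasing,
\[
J:=\int ZU^q\log U>0.
\]

Besides the Harnack inequality, the H\"older estimates, the strong maximum principle and the stability of viscosity solutions (see \cite{CC}), we use three facts. In the first two, $w_k\in W^{2,n}_\loc$ solves $A_k:D^2w_k=f_k$ a.e., where the $A_k$ are measurable and $\lambda I_n\le A_k\le\Lambda I_n$.

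\begin{itemize}
\item \emph{Stability} (\cite[Theorem 3.8]{CCKS}). Suppose that $w_k\to w$ and $f_k\to f$ locally uniformly, and $A_k\to A$ locally in measure. If $A$ is smooth and $f$ is locally H\"older continuous, then $w$ is a classical solution of $A:D^2w=f$.

\item \emph{Lin's estimate} (\cite{Lin}, \cite[Proposition 7.4]{CC}). If $w_k\to0$ and $f_k\to0$ locally uniformly, then $D^2w_k\to0$ locally in measure.

\item \emph{Nondegeneracy of $U$} (\cite{Rey,BE}). The kernel of $L$ in $\dot H^1$ is spanned by $Z,\partial_1U,\dots,\partial_nU$. The form $Q$ is coercive on the orthogonal complement in $\dot H^1$ of these functions and $U$.
\end{itemize}

We also need a linearized Pohozaev identity.

\begin{lem}\label{poh}
Let $\phi\in W^{2,n}_\loc(\R^n)$ be bounded below, or radial. Assume that $\Delta\phi$ is locally bounded and that $|\Delta\phi|\le Cr^{-4}(1+|\phi|)$ for large $r$. Then $\phi$ has a finite limit $\phi(\infty)$, we have $\phi=\phi(\infty)-\Gamma*\Delta\phi$, and
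\begin{equation}\label{pohid}
c_n\phi(\infty)=-\int Z\,L\phi
\end{equation}
for a dimensional constant $c_n>0$. If $\phi(\infty)=0$ and $L\phi$ has compact support, then $\phi\in\dot H^1$.
\end{lem}

\begin{proof}
The spherical mean $m$ of $\phi$ satisfies $|(r^{n-1}m')'|\le Cr^{n-5}(1+|m|)$ for $r\ge r_0$. Hence $|m'|\le Cr^{-2}(1+\sup_{[r_0,r]}|m|)$, and $m$ is bounded by Gronwall's lemma. If $\phi$ is bounded below, the Harnack inequality on annuli shows that $\phi$ is bounded. So $\phi+\Gamma*\Delta\phi$ is a bounded harmonic function, which gives the representation.

Multiply the representation by $VZ$, integrate, and use $Z=\Gamma*(VZ)$. This gives \eqref{pohid} with $c_n=-\int VZ$, which is positive because $r^{n-2}Z$ has a negative limit. Finally, if $\phi(\infty)=0$ and $L\phi$ has compact support, iterating $\phi=\Gamma*(V\phi-L\phi)$ gives $\phi=O(r^{2-n})$ and $D\phi=O(r^{1-n})$.
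\end{proof}

\section{Discussion and proofs}\label{proofs}

\subsection{Outline of the argument}

If $F$ is uniformly close to the Laplacian and $p\le q$, every normalized solution is close to $U$. Its deviation from $U$ solves an approximately linear equation, and the positivity of the solution forces this deviation to be nonnegative at infinity. For the Laplacian, \eqref{pohid} turns this into $p\ge q$.

Although our operator is uniformly close to the Laplacian, its derivative is not. We arrange that its linearization at $U$ has a three-dimensional space of extra Jacobi fields $\psi_t$, $t\in\R^3$. We then correct the operator so that these fields are tangent to a family of exact solutions $v_t$, whose exponents $p_t$ are at our disposal. The extra degeneracy is destroyed to first order when $p$ changes. Consequently a solution near $v_t$, $t\neq 0$, must have $p=p_t$, and cannot have $p>p_t$ as \eqref{pohid} alone would allow. Lastly, we add a penalty term which vanishes on $v_t$ when $p_t\in K$. For the other exponents it makes the value at infinity negative, and so removes the solution.

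\subsection{Proof of Proposition \ref{closed}}
Put $\beta=2/(p-1)$. If the estimate in (i) fails, there are positive solutions $u_k$ on closed balls $\bar B_{d_k}(y_k)$ with $d_k^\beta u_k(y_k)\to\infty$. Let $x_k$ maximize $(d_k-|x-y_k|)^\beta u_k(x)$. Set $m_k=u_k(x_k)$ and $l_k=(d_k-|x_k-y_k|)m_k^{1/\beta}$, so that $l_k\to\infty$. The solutions $m_k^{-1}u_k(x_k+m_k^{-1/\beta}x)$ equal $1$ at the origin and are at most $(1-|x|/l_k)^{-\beta}$ in $B_{l_k}$. They converge to a normalized solution.

Conversely, a positive entire solution violates the estimate in large balls. This proves (i) and (ii). Limits of normalized solutions are normalized solutions, which gives (iii). \qed

\subsection{A degenerate linearization}

An operator sees only the Hessian, so we first explain how to read the point $x$ from it. A computation gives
\[
\frac{D^2U(x)}{U^q(x)}=\sM(x):=-\frac{1+\rho}nI_n+\frac{x\otimes x}{n(n-2)}.
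\]
For $x\ne0$ let $\mathcal N_x=\{N\in\Sy:\trace N=0,\ Nx=0\}$, and let $\Pi_x$ be the orthogonal projection onto $\mathcal N_x$. Suppose that $\tau(M)>0$ and that the largest eigenvalue of $M$ is simple. Then
\[
M/\tau(M)=\sM(\sx)+\sN,\qquad \sN\in\mathcal N_{\sx},
\]
for an eigenvector $\sx=\sx(M)$ of that eigenvalue, unique up to sign, and a unique $\sN=\sN(M)$. These are locally smooth, $0$-homogeneous functions of $M$. The sign of $\sx$ will not matter, and near $D^2U(x)$ we take $\sx$ near $x$. The derivative of $\sN$ at $D^2U(x)$ is $U^{-q}(x)\Pi_x$.

Let $\dot U$ be the radial solution of $L\dot U=-U^q\log U$ with $\dot U(0)=0$. By Lemma \ref{poh} and its proof, $\dot U(\infty)=J/c_n>0$ and $\dot U'=O(r^{-2})$. If $u$ is radial and $D^2u(x)$ is close to $D^2U(x)$, then $\sN(D^2u)=0$, the vector $\sx(D^2u)$ is parallel to $x$, and $1+|\sx|^2/(n(n-2))=nu'/(r\Delta u)$. Therefore
\begin{equation}\label{shift}
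\frac{d}{d\theta}\Big|_{\theta=0}\sx(D^2U+\theta D^2\dot U)=\omega(r)x,\qquad
\omega:=\frac{1+\rho}{2\rho}\Big(\frac{\dot U'}{U'}-q\frac{\dot U}U-\log U\Big).
\end{equation}
The function $\omega$ is real analytic on $(0,\infty)$ and tends to $-\infty$ at infinity. So $\omega'$ has only isolated zeros.

\smallskip

Write $x=(x',x'')\in\R^4\times\R^{n-4}$ and $s=|x'|$. Identify $\R^4$ with the quaternions, with imaginary units $e_1,e_2,e_3$. Let $X_j=(e_jx')\cdot D_{x'}$ and
\[
T:=2X_1^2-X_2^2-X_3^2=3X_1^2-\Delta_{S^3}.
\]
The first order terms cancel, so that $T\phi=s^2B(x):D^2\phi$, where
\[
B(x):=s^{-2}\big(2\,e_1x'\otimes e_1x'-e_2x'\otimes e_2x'-e_3x'\otimes e_3x'\big).
\]
The matrix $B(x)$ is even and $0$-homogeneous in $x$. It belongs to $\mathcal N_x$, and its nonzero eigenvalues are $2,-1,-1$.

The space $L^2(S^3)$ is the orthogonal sum of the spaces on which $-\Delta_{S^3}=k(k+2)$ and $-X_1^2=m^2$, where $0\le m\le k$ and $k-m$ is even. We write $\phi_{km}$ for the corresponding components of a function $\phi$ on $\R^n$, taken in the variable $x'/s$. Then
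\[
T\phi_{km}=d_{km}\phi_{km},\qquad d_{km}=k(k+2)-3m^2,
\]
and $d_{km}=0$ for $k\le1$. Taking components commutes with $L$ and with multiplication by functions of $(s,x'')$. By the nondegeneracy of $U$, the form $Q$ is coercive on the space $\mathcal H\subset\dot H^1$ of functions having only components with $k\ge2$.

The space with $(k,m)=(2,0)$ consists of the components of the Hopf map,
\[
Y_t(x'):=\sqrt3\;t\cdot(\overline{x'}e_1x'),\qquad t\in\R^3.
\]
Here $d_{20}=8$, and the mean of $Y_t^2$ over $S^3$ is $|t|^2$. For $t\ne0$, the quadratic form $Y_t$ has two positive and two negative eigenvalues.

\begin{lem}\label{linear}
There are a function $\kappa=\kappa(s,|x''|)\in C_c^\infty(\{s>0\})$ with $0\le\kappa<2/3$, and a smooth positive function $h=h(s,|x''|)$ on $\R^n$, such that
\[
b:=s^{-2}\kappa,\qquad f:=s^2h,\qquad \psi_t:=h\,Y_t
\]
have the following properties.
\begin{enumerate}
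\item $L\psi_t+bT\psi_t=0$. Moreover $|8b\psi_t|\le\frac14|t|U^q$, and $|D^j\psi_t|\le C|t|r^{-n-j}$ for $j\le2$ and $r\ge1$.
\item If $k\ge2$ and $\phi=\phi_{km}\in\dot H^1$, then $Q(\phi)\ge d_{km}\int b\phi^2$. Equality holds only if $\phi=\psi_t$ for some $t$.
\item With $W:=q(q-1)U^{q-2}\dot U+(1+q\log U)U^{q-1}$, we have
\[
c_*:=\int\big(8s^{-2}\omega\,x\cdot D\kappa+W\big)f^2\ne0.
\]
\end{enumerate}
\end{lem}

\begin{proof}
For $g=g(s,x'')$ put $Q_j(g)=Q(g)+j\int s^{-2}g^2$. If $Y$ is a spherical harmonic of degree $k$ with mean square $1$, then $Q(gY)=Q_{k(k+2)}(g)$. In particular $Q_8$ is coercive.

The function $g_*=-\partial_sU$ satisfies $Q_3(g_*)=0$, because $L\partial_1U=0$. So $Q_8(g_*)=5\int s^{-2}g_*^2$. Since $8\cdot\frac23>5$, there is $\kappa_1(s,|x''|)\in C_c^\infty(\{s>0\})$ with $0\le\kappa_1<2/3$ and $Q_8(g_*)<8\int\kappa_1s^{-2}g_*^2$. Hence
\[
\theta_1:=\inf_g\ \frac{Q_8(g)}{8\int\kappa_1s^{-2}g^2}\in(0,1).
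\]
The weight has compact support, so the infimum is attained. As for any principal eigenvalue, the minimizer $f$ is unique up to a factor and may be taken positive in $\{s>0\}$. By uniqueness it is radial in $x''$. With $\kappa=\theta_1\kappa_1$ we have
\begin{equation}\label{feq}
8\kappa s^{-2}f=-\Delta f-Vf+8s^{-2}f .
\end{equation}
Regard $h=f/s^2$ as a function on $\R^8\times\R^{n-4}$, radial in the first variable. It is a nonnegative finite energy solution of $\Delta h+(V+8b)h=0$ in $\R^{n+4}$. So it is smooth and positive. Since $V=O(r^{-4})$, it decays together with its derivatives like the Newtonian kernel of $\R^{n+4}$. After multiplying $h$ by a small constant, we get (i).

We have $Q_8(g)\ge8\int bg^2$, with equality only for multiples of $f$. This is (ii) for $(k,m)=(2,0)$. For $(k,m)=(2,2)$ we have $d_{km}<0$. For $k\ge3$ we use $\kappa<1$ and $d_{km}\le k(k+2)$ to get
\[
Q_{k(k+2)}(g)\ge\int\big(8\kappa+k(k+2)-8\big)s^{-2}g^2>d_{km}\int bg^2\qquad(g\ne0).
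\]

To obtain (iii) we modify $f$. An integration by parts and \eqref{feq} show that $c_*=\mathcal Q(f)$, where $\mathcal Q$ is the quadratic form
\[
\mathcal Q(g)=\int\big(\Delta g+Vg-8s^{-2}g\big)\Big(2\omega\,x\cdot Dg+\big((n-2)\omega+r\omega'\big)g\Big)+\int Wg^2 .
\]
Let $\varphi=\varphi(s,|x''|)$ be smooth and supported in a fixed compact subset of $\{\kappa>0\}$. Using
\[
2\int\Delta\varphi\;\omega\,x\cdot D\varphi=\int\big((n-2)\omega+r\omega'\big)|D\varphi|^2-2\int r\omega'\varphi_r^2,
\]
we find
\[
\mathcal Q(\varphi)=-2\int r\omega'\varphi_r^2+O\Big(\int\varphi^2\Big).
\]
Take $\varphi=\varphi_0\sin(jr)$, with $\varphi_0\neq0$ supported where $\omega'$ has a fixed sign and with $j$ large. Then $\mathcal Q(\varphi)\ne0$. So $\mathcal Q(f+\theta\varphi)\ne0$ for all small $\theta\ne0$.

Replace $f$ by $f+\theta\varphi$, and \emph{define} the new $\kappa$ by \eqref{feq}. It differs from the old one only on the support of $\varphi$, so $0\le\kappa<2/3$ still holds if $\theta$ is small. The new $f$ is a positive eigenfunction for the new weight, and hence is the principal one. So (i) and (ii) follow as before, and now $c_*\neq0$.
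\end{proof}

The operator $bT$ is symmetric, and $\int Z\,bT\phi=0$ for every $\phi\in W^{2,n}_\loc$. Suppose $\phi$ is bounded and $L\phi+bT\phi=0$. Then $\phi(\infty)=0$ and $\phi\in\dot H^1$ by Lemma \ref{poh}. Its components with $k\le1$ lie in the kernel of $L$, and (ii) applies to the others. Therefore
\begin{equation}\label{kernel}
\phi\mbox{ bounded},\ \ L\phi+bT\phi=0,\ \ \phi(0)=|D\phi(0)|=0\quad\Longrightarrow\quad\phi=\psi_t\mbox{ for some }t.
\end{equation}

We call $\phi\in C^1\cap W^{2,n}_\loc$ \emph{admissible} if $\phi(0)=|D\phi(0)|=0$ and $\liminf_{r\to\infty}\phi\ge0$. Fix a smooth odd function $\gamma$ such that $0\le\gamma'\le1$, $\gamma(\xi)=\xi$ for $|\xi|\le1$, and $\gamma$ is constant on $[2,\infty)$. The next lemma shows that saturating the term $bT\phi$ by $\gamma$ creates no new solutions.

\begin{lem}\label{saturate}
The following holds for all large $R$. Let $\delta\le0$, and let $g\ge0$ be bounded and vanish outside $B_{2R}\setminus B_R$. If $\phi$ is admissible and
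\[
L\phi+U^q\gamma\big(U^{-q}\,bT\phi\big)+g+\delta U^q\log U=0\quad\mbox{a.e.},
\]
then $g=0$, $\delta=0$, and $\phi=\psi_t$ for some $t$.
\end{lem}

\begin{proof}
Constants in this proof do not depend on $R$. Put $y=U^q\gamma(U^{-q}bT\phi)$. Write $y=b\zeta$, with $\zeta=0$ where $b=0$; then $|\zeta|\le|T\phi|$. The product $\zeta(bT\phi-y)$ is nonnegative. Wherever $bT\phi\ne y$ we have $|\zeta|\ge U^q/b\ge1/C$. Hence
\begin{equation}\label{sat1}
\int|bT\phi-y|\le CS,\qquad S:=\int y\,T\phi-\int b\zeta^2.
\end{equation}

Let $\tilde y=\sum_{k\ge2}y_{km}$. It is bounded by a fixed constant and supported in a fixed compact set. Let $\Psi\in\mathcal H$ solve $-L\Psi=\tilde y$. Then $\Psi=\Gamma*(V\Psi+\tilde y)$, and the density is $O(r^{-n-2})$ and has integral zero. So $|D^j\Psi|\le Cr^{1-n-j}$ for large $r$ and $j\le2$. In particular
\[
|T\Psi|\le CR^{-1}|Z|\quad\mbox{in }B_{2R}\setminus B_R.
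\]
By Lemma \ref{poh}, $\phi$ is bounded, and so $D\phi=O(1/r)$. Green's formula gives $\int y_{km}\phi_{km}=\int(y+g)_{km}\Psi_{km}$ for $k\ge2$. Multiplying by $d_{km}$ and summing,
\[
\int y\,T\phi=\sum_{k\ge2}d_{km}Q(\Psi_{km})+\int g\,T\Psi .
\]
If $d_{km}>0$, Lemma \ref{linear}(ii) yields
\[
Q(\Psi_{km})=\int b\zeta_{km}\Psi_{km}\le\Big(\int b\zeta_{km}^2\Big)^{1/2}\Big(\frac{Q(\Psi_{km})}{d_{km}}\Big)^{1/2}.
\]
Thus $d_{km}Q(\Psi_{km})\le\int b\zeta_{km}^2$, which is also true when $d_{km}\le0$. It follows that
\begin{equation}\label{sat2}
S\le\int g\,T\Psi\le\frac CR\int|Z|g .
\end{equation}
Since $Z<0$ outside $B_R$, we obtain from \eqref{pohid}, \eqref{sat1} and \eqref{sat2}
\[
0\le c_n\phi(\infty)=\int Z(y-bT\phi)-\int|Z|g+\delta J\le\Big(\frac CR-1\Big)\int|Z|g+\delta J.
\]
If $R>C$ this forces $g=0$ and $\delta=0$. Then $S=0$, so $y=bT\phi$, and \eqref{kernel} applies.
\end{proof}

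Fix a nonzero $\chi\in C_c^\infty(1,2)$ with $\chi\ge0$. Let $\chi_R(x)=m_R\chi(r/R)$, where $m_R$ is chosen so that
\[
\int ZU^q\chi_R=-1 .
\]
Then $m_R$ is comparable to $R^n$. Set $\Xi(M):=\tau(M)\chi_R(\sx(M))$. Let $\phi_R$ be the radial solution of $L\phi_R=-U^q\chi_R$ which vanishes in $B_R$. As $U^q\chi_R\le CR^{-2}$, the Gronwall argument in Lemma \ref{poh} gives $|\phi_R|\le C$ uniformly in $R$. For a unit vector $e\in\R^3$ define
\[
c_R(e):=\int q(q-1)U^{q-2}\phi_R\psi_e^2+\int\psi_e\,D\Xi(D^2U):D^2\psi_e .
\]
The first integral is $O(R^{-6})$. In $B_{2R}\setminus B_R$ we have $|D^2\psi_e|\le CR^{-n-2}$ and $|\Delta\psi_e|=|V\psi_e|\le CR^{-n-4}$. There also $|\sM|\le CR^2$, and $D\sM$ has a left inverse of norm $O(1/R)$. So the derivative of $\sx$ at $D^2U$ in the direction $D^2\psi_e$ is $O(U^{-q}R^{-n-3})$, and $D\Xi(D^2U):D^2\psi_e=O(R^{-4})$. Altogether $c_R(e)=O(R^{-4})$.

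We now fix $R$ so large that $\kappa$ is supported in $B_R$, Lemma \ref{saturate} holds, and
\begin{equation}\label{Rchoice}
J\,|c_R(e)|<|c_*|\quad\mbox{for all }|e|=1.
\end{equation}

\subsection{Construction of the operator}

We begin with the functions that will become solutions.

\begin{lem}\label{family}
For $(t,p)$ near $(0,q)$ there are even positive functions $u_{t,p}$ and numbers $\ell_{t,p}$, smooth in all variables, such that $u_{t,p}(0)=1$ and
\[
-\Delta u_{t,p}=u_{t,p}^p+8b\psi_t+\ell_{t,p}U^q\chi_R .
\]
Moreover $u_{t,q}=U+\psi_t+O(|t|^2U)$, $\ell_{t,p}=O(|t|^2+|p-q|)$, and
\begin{equation}\label{weighted}
|D^j(u_{t,p}-U)|\le C(|t|+|p-q|)(1+r)^{2-n-j},\qquad j\le2.
\end{equation}
\end{lem}

\begin{proof}
Let $\mathcal X$ be the space of even continuous functions with finite norm $\sup|u|/U$. Convolution with $\Gamma$ maps even functions of size $O((1+r)^{-n-1})$ boundedly into $\mathcal X$. Hence
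\[
(u,\ell,t,p)\mapsto\big(u-\Gamma*(u^p+8b\psi_t+\ell U^q\chi_R),\ u(0)-1\big)\in\mathcal X\times\R
\]
is smooth near $(U,0,0,q)$. Its derivative in $(u,\ell)$ at that point is a compact perturbation of the identity. If $(\phi,\ell)$ is in the kernel, then $\ell=0$ by \eqref{pohid}. So $\phi$ is a multiple of $Z$ vanishing at the origin, that is, $\phi=0$.

The implicit function theorem now applies. By Lemma \ref{linear}(i), the derivative of $(u,\ell)$ in the direction $t$ is $(\psi_t,0)$. Smoothness in $x$ and \eqref{weighted} follow from rescaled interior estimates.
\end{proof}

The parameter $t$ can also be read from the Hessian. Indeed, for every $x\ne0$ the map $t\mapsto U^{-q}(x)\Pi_xD^2\psi_t(x)$ is injective. To see this, restrict the form $D^2\psi_t(x)$ to $\{\xi\in\R^4:\xi\cdot x'=0\}\subset x^\perp$. The restriction equals $hD^2Y_t$ plus a multiple of the identity. If $t\ne0$, then $D^2Y_t$ is indefinite on every subspace of dimension at least three. So $D^2\psi_t(x)$ is not a multiple of the identity on $x^\perp$, which means that $\Pi_xD^2\psi_t(x)\ne0$. Let $\sR_x:\mathcal N_x\to\R^3$ be the least squares left inverse of this map. It is smooth and even in $x$.

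The construction depends on small parameters $\eta,\mu,\ep>0$ and $\nu\ge0$. We first fix $\eta$ and $\mu$, then $\ep$, and finally $\nu\leq\ep$, which is taken small in terms of $\ep$. Choose a smooth $\pi:\R^3\to[0,1]$ with maximum $1$ and support in $\{1/4\le|t|\le3/4\}$. Set
\[
p_t:=q-\nu\pi(t/\ep),\qquad v_t:=u_{t,p_t},\qquad u_t:=u_{t,q}.
\]
Let $\mathcal A=\{r_1<r<3R\}$, $r_1>0$, be an annulus containing the supports of $\kappa$ and $\chi_R$. For $x$ near $\bar{\mathcal A}$ and small $t$ put
\[
\Theta_\nu(x,t):=(\sx,\sR_{\sx}\sN)\quad\mbox{evaluated at }M=D^2v_t(x).
\]
We have $\Theta_\nu(x,0)=(x,0)$, and at $t=0$ the $t$-derivative of the second component is the identity. The map $\Theta_0$ does not depend on $\ep$, and it is a diffeomorphism between neighborhoods of $\bar{\mathcal A}\times\{0\}$. Also $\Theta_\nu\to\Theta_0$ smoothly as $\nu\to0$. So, for small $\eta$ and $\nu$, we may define on the cone
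\[
\mathcal C:=\{M:\ \sx(M)\in\mathcal A,\ |\sN(M)|<\eta\}
\]
the smooth, $0$-homogeneous functions $(\bx,\bt):=\Theta_\nu^{-1}(\sx,\sR_{\sx}\sN)$. Changing the sign of $\sx$ changes only the sign of $\bx$. By construction, $(\bx,\bt)=(x,t)$ at $D^2v_t(x)$, and $\bt=0$ where $\sN=0$.

For $M\in\mathcal C$ let $H^\sharp(M):=\kappa(\sx)B(\sx):M$ and
\[
H_\nu(M):=H^\sharp(M)+\tau(M)\,\mathcal E_\nu(\bx,\bt),\qquad
\mathcal E_\nu(x,t):=\frac{-\Delta v_t-v_t^{p_t}-H^\sharp(D^2v_t)}{-\Delta v_t}(x).
\]
The function $\mathcal E_\nu$ is even in $x$. Both $H_\nu$ and $\Xi$ vanish when $\sx$ is in a fixed neighborhood of $\partial\mathcal A$. When they, or their derivatives, are evaluated at $D^2v_t(x)$ with $x\notin\mathcal A$, we take the value to be zero. For small $t$ we then have
\begin{equation}\label{Hv}
H_\nu(D^2v_t)=-\Delta v_t-v_t^{p_t}=8b\psi_t+\ell_{t,p_t}U^q\chi_R\quad\mbox{in }\R^n.
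\end{equation}
Note that $H_0$ does not depend on $\ep$. We claim that
\begin{equation}\label{DH}
H_\nu(M)=0\quad\mbox{and}\quad DH_0(M)=\kappa(\sx)B(\sx)\qquad\mbox{if }\sN(M)=0.
\end{equation}
Such an $M$ is a linear combination of $I_n$ and $\sx\otimes\sx$. Since $B(z)\in\mathcal N_z$, the function $z\mapsto\kappa(z)B(z):M$ vanishes to second order at $z=\sx$. This proves \eqref{DH} for $H^\sharp$. It follows that $H^\sharp(D^2u_t)=bT\psi_t+O(|t|^2)=8b\psi_t+O(|t|^2)$. Hence $\mathcal E_0=O(|t|^2)$ and $\mathcal E_\nu(x,0)=0$, and the claim follows.

\smallskip

Now let $K\subseteq[q-\nu,q]$ be closed. Fix a smooth $\fa_0:\R^3\to[0,1]$ which vanishes exactly on the closed unit ball and equals $1$ for $|t|\ge2$. Choose a smooth $\fa_K\ge0$ on $\R^3$, with $\|\fa_K\|_{C^1}\le\nu$, whose zero set is the closed set $\{t:p_t\in K\cup\{q\}\}$. Put
\[
\fa(t):=\mu\ep\,\fa_0(t/\ep)+\fa_K(t).
\]
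Let $\xi$ be a smooth function of $|\sN|$ with values in $[0,1]$, equal to $1$ for $|\sN|\le\eta/3$ and to $0$ for $|\sN|\ge2\eta/3$. Our operator is
\begin{equation}\label{defF}
F:=\tau-G,\qquad G:=\xi\Big[\ep\tau\,\gamma\Big(\frac{H_\nu}{\ep\tau}\Big)+\fa(\bt)\,\Xi\Big]\ \mbox{ in }\mathcal C,\qquad G:=0\ \mbox{ elsewhere}.
\end{equation}
When $\nu=0$ we denote it by $F^\ep$. It has the following properties.

\smallskip

(a) The function $G$ is $1$-homogeneous and smooth away from $0$. It is supported in a fixed cone $\{|M|\le C\tau(M)\}$, and $|G|\le C\ep|\tau|$. For fixed $\ep$, we have $F\to F^\ep$ in $C^1(\{|M|=1\})$ as $\nu\to0$, uniformly in $K$.

(b) Since $\gamma(\theta)-\theta\gamma'(\theta)$ is bounded, \eqref{DH} gives
\[
DG=\xi\gamma'\kappa(\sx)B(\sx)+O(\eta+\mu)+O_\eta(\ep)+o_{\nu\to0}(1)\quad\mbox{in }\mathcal C.
\]
For $0\le\theta\le1$ the eigenvalues of $I_n+\theta\kappa B$ lie in $[1/3,7/3]$. So (H1) holds with $\lambda=1/4$, $\Lambda=3$ when the parameters are small.

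(c) If $M\in\mathcal C$ has an eigenvalue of multiplicity $n-1$, then $\sN=0$ and $\bt=0$. So $G(M)=0$, by \eqref{DH} and $\fa(0)=0$.

(d) If $|t|\le2\ep$, then
\begin{equation}\label{Fv}
F(D^2v_t)=v_t^{p_t}-\fa(t)\,\Xi(D^2v_t)\quad\mbox{in }\R^n.
\end{equation}
Indeed, in $\mathcal A$ we have $\xi=1$ at $D^2v_t$. There \eqref{Hv} and Lemma \ref{linear}(i) give $|H_\nu|/\tau\le\ep/2+O(\ep^2+\nu)<\ep$, so $\gamma$ acts as the identity. Outside $\mathcal A$, the matrix $D^2v_t$ is not in the support of $G$. On bounded sets this holds because $D^2v_t$ is close to $D^2U$. For large $r$ it holds because $|D^2v_t|\ge cr|\Delta v_t|$, by \eqref{weighted}.

(e) By (a), a positive solution of \eqref{model} satisfies $u^p/2\le-\Delta u\le2u^p$ in the viscosity sense, and hence in the sense of distributions. So $u\in W^{2,j}_\loc$ for all finite $j$, the equation holds a.e., and $|G(D^2u)|\le C\ep u^p$. Also $\alpha^*(F)=n-2$, so $p>n/(n-2)$ by Theorem \ref{thmAS}.

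\subsection{Jacobi fields}

For small $t$ and $\delta,a\in\R$, consider
\[
\mathcal J_t(\phi,\delta,a):=\Delta\phi+DH_0(D^2u_t):D^2\phi+qu_t^{q-1}\phi+\delta u_t^q\log u_t+a\,\Xi(D^2u_t).
\]
Here $\delta$ represents a change of the exponent and $a$ the size of the penalty. We shall impose the condition
\begin{equation}\label{orth}
\int b\,\phi\,\psi_e=0\quad\mbox{for all }e\in\R^3.
\end{equation}
For $t=0$, the triple $(\dot U,1,0)$ is a solution of $\mathcal J_t=0$ with $\phi(\infty)>0$. It reflects the existence of solutions of \eqref{lapl} for $p>q$. The next lemma, which is the heart of the proof, shows that there is no such solution when $t\ne0$.

\begin{lem}\label{jacobi}
There is $t_0>0$ with the following property. Let $|t|\le t_0$ and $a\ge0$. Let $\phi$ be an admissible solution of $\mathcal J_t(\phi,\delta,a)=0$ which satisfies \eqref{orth}. If $t\ne0$ or $\delta\le0$, then $\phi=0$ and $\delta=a=0$.
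\end{lem}

\begin{proof}
Otherwise there are counterexamples $(\phi_k,\delta_k,a_k)$ with $t_k\to0$. Each $\phi_k$ is bounded, by Lemma \ref{poh}, and we normalize so that $\|\phi_k\|_{L^\infty}+|\delta_k|+a_k=1$. By Schauder estimates, $(\phi_k,\delta_k,a_k)\to(\phi,\delta,a)$ with convergence in $C^2_\loc$. Since $|\Delta\phi_k|\le C(1+r)^{-4}$, the representation in Lemma \ref{poh} shows that the convergence is uniform on $\R^n$. So the limit is nontrivial and admissible. By \eqref{DH},
\[
L\phi+bT\phi+\delta U^q\log U+aU^q\chi_R=0 .
\]
Applying \eqref{kernel} and \eqref{orth} to $\phi-\delta\dot U-a\phi_R$, we find $\phi=\delta\dot U+a\phi_R$. By \eqref{pohid}, $\delta J-a=c_n\phi(\infty)\ge0$. As the limit is nontrivial,
\begin{equation}\label{da}
\delta>0\quad\mbox{and}\quad0\le a\le\delta J.
\end{equation}
In particular $\delta_k>0$, so $t_k\ne0$, and we may assume that $t_k/|t_k|\to e$.

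We have $\int\psi_e\,\mathcal J_0(\phi_k,\delta_k,a_k)=0$. This is because $L+bT$ is symmetric and annihilates $\psi_e$, and $\psi_e$ is orthogonal to radial functions. Hence
\[
\frac1{|t_k|}\int\psi_e\,(\mathcal J_{t_k}-\mathcal J_0)(\phi_k,\delta_k,a_k)=0.
\]
By \eqref{weighted} the integrands, divided by $|t_k|$, are bounded by $C(1+r)^{-n-4}$. In the limit,
\begin{multline*}
\int\psi_e\Big[D^2H_0(D^2U)(D^2\psi_e,D^2\phi)+q(q-1)U^{q-2}\psi_e\phi\\
+\delta(1+q\log U)U^{q-1}\psi_e+a\,D\Xi(D^2U):D^2\psi_e\Big]=0 .
\end{multline*}
To compute the first term, we differentiate $DH_0$ in the direction $D^2\phi$. Since $\phi$ is radial, $\sN=0$ along the line $D^2U+\theta D^2\phi$, so \eqref{DH} applies on this line. Recall that $B$ is $0$-homogeneous and that $\phi_R=0$ near the support of $\kappa$. By \eqref{shift},
\[
D^2H_0(D^2U)(D^2\psi_e,D^2\phi)=\delta\,\omega\,(x\cdot D\kappa)\,B:D^2\psi_e=8\delta s^{-2}\omega\,(x\cdot D\kappa)\,\psi_e .
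\]
The mean of $\psi_e^2$ in the variable $x'/s$ is $f^2$. So the identity above reads
\[
c_*\delta+c_R(e)\,a=0 .
\]
This contradicts \eqref{Rchoice} and \eqref{da}.
\end{proof}

\subsection{Comparison of an entire solution with $v_t$}

From now on $2\ep\le t_0$. Let $u$ be a positive solution of \eqref{model}, let $|t|\le2\ep$, and put $w=u-v_t$. By \eqref{Fv},
\begin{equation}\label{weq}
A:D^2w+(u^p-v_t^p)+(v_t^p-v_t^{p_t})+\fa(t)\,\Xi(D^2v_t)=0\quad\mbox{a.e.},
\end{equation}
where
\[
A:=I_n+\int_0^1DG(D^2v_t+\theta D^2w)\,d\theta
\]
is uniformly elliptic. We know nothing about $u$ far from the origin except that it is positive. This turns out to be enough.

\begin{lem}\label{exterior}
There are $R_1$ and $C$, independent of $\ep,\nu,K$, such that if $|p-q|$ is small, then
\[
w\ge-\frac Cr\Big(\max_{\partial B_{R_1}}|w|+|p-p_t|\Big)\quad\mbox{for }r\ge R_1 .
\]
\end{lem}

\begin{proof}
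Write $v=v_t$. By \eqref{weighted}, we may take $R_1>3R$ so large that for $r\ge R_1$
\[
v_{rr}\ge5r^{-2}v,\quad v^{p_t}\le Cr^{-3}v,\quad pv^{p-1}\le\tfrac12r^{-2},\quad|v^p-v^{p_t}|\le C|p-p_t|r^{-3}.
\]
Suppose that $m:=\sup_{r\ge R_1}r(v-u)$ is positive. It is attained, since $u>0$ and $rv\to0$. If it is attained on $\partial B_{R_1}$, we are done.

Otherwise $\varphi=v-m/r$ touches $u$ from below at a point with $r>R_1$. At that point $m/r<v$, because $u>0$. Hence $\varphi_{rr}\ge3r^{-2}v$, whereas
\[
\tau(D^2\varphi)=v^{p_t}-(n-3)mr^{-3}\le Cr^{-3}v .
\]
If $R_1$ is large, (a) shows that $G(D^2\varphi)=0$. The supersolution property and convexity then give
\[
v^{p_t}-(n-3)mr^{-3}\ge u^p\ge v^p-pv^{p-1}m/r\ge v^p-\tfrac12mr^{-3}.
\]
Therefore $m\le C|p-p_t|$.
\end{proof}

\begin{lem}\label{tangent}
Let $F_k$ be operators of the form \eqref{defF}, with small parameters $\ep_k$ and with $\nu_k\to0$. Let $u_k$ be normalized solutions for $F_k$, with exponents $p_k\to q$. Let $|t_k|\le2\ep_k$ and $t_k\to t$. Write $v_k$, $p_k'$, $\fa_k$ for the corresponding $v_{t_k}$, $p_{t_k}$, $\fa(t_k)$. Assume that:
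\begin{enumerate}
\item $w_k:=u_k-v_k$ satisfies \eqref{orth}, and $w_k\to0$ locally uniformly;
\item the matrices $A_k$ in \eqref{weq} converge to $I_n+DH_0(D^2u_t)$ locally in measure;
\item either $t\ne0$, or $p_k\le p_k'$ for all large $k$.
\end{enumerate}
Then $p_k=p_k'$, $\fa_k=0$ and $u_k=v_k$ for all large $k$.
\end{lem}

\begin{proof}
Let $\sigma_k=\sup_{B_{R_1}}|w_k|+|p_k-p_k'|+\fa_k$. If $\sigma_k=0$, then $w_k\ge0$ by Lemma \ref{exterior}. So $w_k\equiv0$, by \eqref{weq} and the strong maximum principle.

Suppose that $\sigma_k>0$ along a subsequence, and let $\phi_k=w_k/\sigma_k$. By Lemma \ref{exterior}, $\phi_k\ge-C/(1+r)$. By \eqref{weq}, $|A_k:D^2\phi_k|\le C(1+|\phi_k|)$. The Harnack inequality and the H\"older estimates give $\phi_k\to\phi$ locally uniformly. We may also assume that $(p_k-p_k')/\sigma_k\to\delta$ and $\fa_k/\sigma_k\to a$. By stability, $\mathcal J_t(\phi,\delta,a)=0$. Moreover \eqref{orth} holds, and
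\[
\sup_{B_{R_1}}|\phi|+|\delta|+a=1.
\]

We have $\phi_k(0)=|D\phi_k(0)|=0$, since $u_k$ is normalized and $v_k$ is even. In a fixed ball around the origin, $D^2v_k$ stays at a positive distance from the support of $G_k$. There (e) gives $|G_k(D^2u_k)|\le C\ep_k|D^2w_k|$, and hence $|\Delta\phi_k|\le C\ep_k|D^2\phi_k|+C$. As $\ep_k$ is small, the Calder\'on--Zygmund estimate bounds $\phi_k$ in $W^{2,2n}$ near the origin. So $D\phi(0)=0$, and $\phi$ is admissible. This contradicts Lemma \ref{jacobi}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We first find all the solutions for the operator $F^\ep$.

\begin{prop}\label{classify}
If $\ep$ is small, $p\le q$, and $u$ is a normalized solution of $F^\ep(D^2u)=u^p$, then $p=q$ and $u=u_t$ for some $|t|\le\ep$.
\end{prop}

\begin{proof}
Suppose that $(u_k,p_k)$ are counterexamples for $\ep_k\to0$. By (e), they converge to a normalized solution of \eqref{lapl} with $n/(n-2)\le p\le q$. Theorem \ref{thmGS} shows that $p_k\to q$ and $u_k\to U$ locally uniformly.

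\emph{Step 1: the distance to $U$ is $O(\ep_k)$.} Let
\[
\sigma_k=\sup_{B_{R_1}}|u_k-U|+|p_k-q|+\ep_k,\qquad\phi_k=(u_k-U)/\sigma_k.
\]
Lemma \ref{exterior} with $t=0$ gives $\phi_k\ge-C/(1+r)$, and (e) gives $|\Delta\phi_k|\le C(1+|\phi_k|)$. By the Harnack inequality, $\phi_k$ is bounded in $W^{2,2n}_\loc$. So it converges in $C^1_\loc$ to an admissible function $\phi$.

If $\ep_k/\sigma_k\to0$, then $L\phi+\delta U^q\log U=0$ with $\delta\le0$ and $\sup_{B_{R_1}}|\phi|+|\delta|=1$. By \eqref{pohid}, $\delta=\phi(\infty)=0$. The nondegeneracy of $U$ then gives $\phi=0$, a contradiction. Hence $\sigma_k\le C\ep_k$.

\emph{Step 2: the limit equation.} By Step 1, $(u_k-U)/\ep_k$ converges in $C^1_\loc$ to an admissible function, which we again call $\phi$. Also $(p_k-q)/\ep_k\to\delta\le0$. By \eqref{DH} and \eqref{defF}, locally uniformly in $(x,P)\in\R^n\times\Sy$,
\[
\frac{G_k(D^2U+\ep_kP)}{\ep_k}\longrightarrow U^q\gamma\big(U^{-q}\kappa B:P\big)+\mu\,\fa_0\big(U^{-q}\sR_x\Pi_xP\big)U^q\chi_R .
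\]
So $\phi$ solves the equation of Lemma \ref{saturate}, with
\[
g=\mu\,\fa_0(U^{-q}\sR_x\Pi_xD^2\phi)\,U^q\chi_R.
\]
It does so in the viscosity sense, and hence a.e., because $\phi\in W^{2,2n}_\loc$. We conclude that $\delta=0$, $g=0$ and $\phi=\psi_{\bar t}$ for some $\bar t\in\R^3$. Then $g=\mu\fa_0(\bar t)U^q\chi_R$, so $|\bar t|\le1$.

\emph{Step 3: conclusion.} The map which sends $t$ to the linear form $e\mapsto\int b\,u_t\psi_e$ is a diffeomorphism near $t=0$. So there are $t_k=\ep_k(\bar t+o(1))$ such that $w_k=u_k-u_{t_k}$ satisfies \eqref{orth}. By Step 2, $w_k=o(\ep_k)$ locally uniformly, $p_k-q=o(\ep_k)$, and $\fa(t_k)=o(\ep_k)$. By \eqref{weq} and Lin's estimate, $D^2w_k/\ep_k\to0$ locally in measure, and along a subsequence a.e.

Consider a point $x$ where this convergence holds, and the matrices $D^2u_{t_k}+\theta D^2w_k$, $0\le\theta\le1$, at $x$. If $x\notin\mathcal A$, they lie outside the support of $G_k$ for large $k$. If $x\in\mathcal A$, then at these matrices
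\[
\xi=1,\qquad|H_0|/\tau\le\ep_k\big(\tfrac14+o(1)\big),\qquad\bt/\ep_k\to\bar t.
\]
Since $\fa_0(\bar t)=0$ and $D\fa_0(\bar t)=0$, in both cases $A_k(x)\to I_n+\kappa(x)B(x)$.

Lemma \ref{tangent} now applies, with $t=0$ and $p_k\le q=p_k'$. It gives $p_k=q$, $u_k=u_{t_k}$ and $\fa(t_k)=0$. The last equality means that $|t_k|\le\ep_k$, and we have a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\ep$ so small that everything above applies and $|G|\le\ep_0|\tau|$. For small $\nu>0$ and closed $K\subseteq[q-\nu,q]$, let $F$ be given by \eqref{defF}. Its smoothness, (H1), (H2), (i) and (ii) follow from (a)--(c).

\emph{Existence.} If $p\ge q$, the positive radial solutions of \eqref{lapl} solve \eqref{model}, by (ii). If $p\in K$, choose $|t|\le\ep$ with $p_t=p$. Then $\fa(t)=0$, so $v_t$ solves \eqref{model}, by \eqref{Fv}. Together with \eqref{weighted}, this proves (iii).

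\emph{Nonexistence.} We claim that if $\nu$ is small enough, then $E(F)\cap(1,q)\subseteq K$ for every $K$. If not, there are $\nu_k\to0$, closed sets $K_k\subseteq[q-\nu_k,q]$, corresponding operators $F_k$, and exponents $p_k<q$ in $E(F_k)\setminus K_k$. Let $u_k$ be normalized solutions, as given by Proposition \ref{closed}. By (a) and (e) they converge to a normalized solution for $F^\ep$. Proposition \ref{classify} shows that $p_k\to q$ and $u_k\to u_t$ for some $|t|\le\ep$.

As $\nu\to0$, the map $t\mapsto v_t$ converges smoothly to $t\mapsto u_t$. So, as in Step 3, there are $t_k\to t$ such that $w_k=u_k-v_{t_k}$ satisfies \eqref{orth}. We have $w_k\to0$ locally uniformly and $\fa(t_k)\to0$. By \eqref{weq} and Lin's estimate, $D^2w_k\to0$ locally in measure. Since $F_k\to F^\ep$ in $C^1$ and $\fa_0$ vanishes with its gradient at $t/\ep$, it follows that $A_k\to I_n+DH_0(D^2u_t)$ locally in measure. Finally, if $t=0$, then $p_{t_k}=q>p_k$ for large $k$.

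All the hypotheses of Lemma \ref{tangent} hold. Hence $p_k=p_{t_k}$ and $\fa_{K_k}(t_k)=0$ for large $k$. By the choice of $\fa_{K_k}$, this means that $p_k\in K_k\cup\{q\}$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} S.~N. Armstrong and B.~Sirakov, \emph{Sharp Liouville results for fully nonlinear equations with power-growth nonlinearities}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 10 (2011), 711--728.

\bibitem{ASS} S.~N. Armstrong, B.~Sirakov and C.~K. Smart, \emph{Fundamental solutions of homogeneous fully nonlinear elliptic equations}, Comm. Pure Appl. Math. 64 (2011), 737--777.

\bibitem{BE} G.~Bianchi and H.~Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. 100 (1991), 18--24.

\bibitem{CC} L.~A. Caffarelli and X.~Cabr\'e, \emph{Fully nonlinear elliptic equations}, Amer. Math. Soc. Colloq. Publ. 43, 1995.

\bibitem{CCKS} L.~Caffarelli, M.~G. Crandall, M.~Kocan and A.~\'Swi\c{e}ch, \emph{On viscosity solutions of fully nonlinear equations with measurable ingredients}, Comm. Pure Appl. Math. 49 (1996), 365--397.

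\bibitem{CGS} L.~A. Caffarelli, B.~Gidas and J.~Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. 42 (1989), 271--297.

\bibitem{CL} A.~Cutr\`i and F.~Leoni, \emph{On the Liouville property for fully nonlinear equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 17 (2000), 219--245.

\bibitem{EFQ} M.~J. Esteban, P.~Felmer and A.~Quaas, \emph{Large critical exponents for some second order uniformly elliptic operators}, Comm. Partial Differential Equations 32 (2007), 543--556.

\bibitem{FQ} P.~L. Felmer and A.~Quaas, \emph{On critical exponents for the Pucci's extremal operators}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 20 (2003), 843--865.

\bibitem{GN} N.~Garay and J.~Novoa, \emph{Failure of the subcritical Liouville property for the Lane--Emden equation on $\mathbb Z^d$}, arXiv:2612.03397.

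\bibitem{GS} B.~Gidas and J.~Spruck, \emph{Global and local behavior of positive solutions of nonlinear elliptic equations}, Comm. Pure Appl. Math. 34 (1981), 525--598.

\bibitem{HNY} Q.~Han, N.~Nadirashvili and Y.~Yuan, \emph{Linearity of homogeneous order-one solutions to elliptic equations in dimension three}, Comm. Pure Appl. Math. 56 (2003), 425--432.

\bibitem{LO} H.~B. Lawson and R.~Osserman, \emph{Non-existence, non-uniqueness and irregularity of solutions to the minimal surface system}, Acta Math. 139 (1977), 1--17.

\bibitem{Li} Y.~Y. Li, \emph{Prescribing scalar curvature on $S^n$ and related problems, Part I}, J. Differential Equations 120 (1995), 319--410.

\bibitem{Lin} F.-H. Lin, \emph{Second derivative $L^p$-estimates for elliptic equations of nondivergent type}, Proc. Amer. Math. Soc. 96 (1986), 447--451.

\bibitem{MNP} L.~Maia, G.~Nornberg and F.~Pacella, \emph{A dynamical system approach to a class of radial weighted fully nonlinear equations}, arXiv:2006.13093.

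\bibitem{NV} N.~Nadirashvili and S.~Vl\u{a}du\c{t}, \emph{Nonclassical solutions of fully nonlinear elliptic equations}, Geom. Funct. Anal. 17 (2007), 1283--1296.

\bibitem{PQS} P.~Pol\'a\v cik, P.~Quittner and Ph.~Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems, I}, Duke Math. J. 139 (2007), 555--579.

\bibitem{Rey} O.~Rey, \emph{The role of the Green's function in a non-linear elliptic equation involving the critical Sobolev exponent}, J. Funct. Anal. 89 (1990), 1--52.

\end{thebibliography}

\end{document}
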